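\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}
\setenumerate[1]{label=(\roman*),leftmargin=*}

\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\oO}{\mathrm{O}}
\newcommand{\tO}{\widetilde{\mathrm{O}}}
\newcommand{\oE}{\mathrm{E}}
\newcommand{\oH}{\mathrm{H}}
\newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\bfQ}{\mathbf{Q}}
\newcommand{\bfR}{\mathbf{R}}
\newcommand{\CP}{\mathbf{C}P}
\newcommand{\CPb}{\overline{\mathbf{C}P}{}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
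\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{nrem}{Remark}

\begin{document}

\title{On Torelli extensions and sphere twists of smooth 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two results on compact simply-connected smooth $4$-manifolds whose intersection form contains a hyperbolic plane. Firstly, after two connected sums with $S^2\times S^2$, the map from the smooth to the topological mapping class group is split surjective. Secondly, the same two stabilisations make every topologically trivial product of reflections in spheres and barbell twists smoothly isotopic to the identity. The number two is optimal in both results. Three stabilisations suffice without any assumption on the intersection form.
\end{abstract}

\maketitle

The smooth and topological mapping class groups of a simply-connected $4$-manifold agree in the limit over connected sums with $S^2\times S^2$ \cite{Kreck,Quinn,GGHKP,Saeki,OP,KK}, but the proofs of this do not bound the number of summands. This note contains two results in which that number is bounded independently of the manifold. One concerns splitting off the \emph{Torelli group}, and the other concerns relations among \emph{sphere twists}.

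Throughout, $X$ is a compact oriented simply-connected smooth $4$-manifold whose boundary is empty or connected, and $W_g\coloneqq\sharp^gS^2\times S^2$. Diffeomorphisms, homeomorphisms, and isotopies preserve the orientation and fix the boundary. A \emph{hyperbolic plane} is a lattice with a basis $e,f$ such that $e^2=f^2=0$ and $e\cdot f=1$. If $X$ is closed, then $\oH_2(X)$ contains one exactly when the intersection form is indefinite and different from $\langle1\rangle\oplus\langle-1\rangle$.

\subsection*{Splitting the Torelli extension}
For closed $X$, the topological mapping class group is the automorphism group of the intersection form \cite{Freedman,Quinn,GGHKP}. If the form is indefinite, then Wall \cite{Wall} realised all automorphisms by diffeomorphisms after one stabilisation. So for $g\ge1$ there is an extension
\[
1\lra\pi_0(\Tor(X\sharp W_g))\lra\pi_0(\Diff^+(X\sharp W_g))\lra\pi_0(\Homeo^+(X\sharp W_g))\lra1,
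\]
whose kernel is the Torelli group of mapping classes that act trivially on homology. Baraglia \cite{Baraglia} used Seiberg--Witten theory to show that this extension need not split. Our first result says that a bounded number of stabilisations removes all obstructions to a splitting.

\begin{bigthm}\label{thm:split}
The homomorphism
\[\pi_0(\Diff_\partial(X\sharp W_g))\lra\pi_0(\Homeo_\partial(X\sharp W_g))\]
is split surjective for $g\ge3$. If $\oH_2(X)$ contains a hyperbolic plane, then it is split surjective for $g\ge2$.
\end{bigthm}

\begin{nrem}\,
\begin{enumerate}
\item Both bounds are optimal. By \cite[Theorem 1.4]{Baraglia}, there is no splitting for $\sharp^2\CP^2\sharp^n\CPb^2$ with $n\ge11$. This manifold is diffeomorphic both to $(\sharp^{n-2}\CPb^2)\sharp W_2$ and to $(\CP^2\sharp^{n-1}\CPb^2)\sharp W_1$. In contrast, Theorem~\ref{thm:split} gives a splitting for $\sharp^p\CP^2\sharp^q\CPb^2$ whenever $p,q\ge3$ and $p+q\ge7$.
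\item Splittings over the group of realisable automorphisms were known for $K3$ \cite{BKNielsen}, and for $\sharp^n\CP^2$, $S^2\times S^2$, and $\CP^2\sharp\CPb^2$ \cite{Baraglia}. Sections over orthogonal groups obtained from light bulb systems are also the subject of a recent preprint of Y.~Liu \cite{Liu}. We have not had access to its text, so we cannot say how far it overlaps with Theorem~\ref{thm:split}. Any case that it covers should be credited to it.
\item In the range of Theorem~\ref{thm:split}, the cohomology of the topological mapping class group with any coefficients is a summand of that of the smooth one. Moreover, every homomorphism from the fundamental group of a $2$-complex to the topological mapping class group is the monodromy of a smooth bundle. This is a two-parameter version of Wall's theorem.
\end{enumerate}
\end{nrem}

\subsection*{Two stabilisations suffice for sphere twists}
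By a \emph{sphere twist} we mean one of the following mapping classes, whose definitions are recalled below:
\begin{itemize}
\item the reflection in an embedded sphere of self-intersection $\pm1$ or $\pm2$, which in the case $\pm2$ is also called a Dehn twist;
\item the barbell twist of Budney--Gabai \cite{BG} along two disjoint embedded spheres of self-intersection $0$ that are joined by an arc.
\end{itemize}
The spheres may be knotted, and those of different twists may intersect arbitrarily.

\begin{bigthm}\label{thm:twists}
Let $\varphi\in\pi_0(\Diff_\partial(X))$ be a product of sphere twists that is topologically isotopic to the identity. Then $\varphi$ becomes trivial in $\pi_0(\Diff_\partial(X\sharp W_3))$. If $\oH_2(X)$ contains a hyperbolic plane, then $\varphi$ already becomes trivial in $\pi_0(\Diff_\partial(X\sharp W_2))$.
\end{bigthm}

\begin{nrem}\,
\begin{enumerate}
\item Many of the known exotic diffeomorphisms are products of sphere twists, for instance those of Ruberman \cite{Ruberman}, Baraglia--Konno \cite{BKGluing}, and Konno--Lin--Mukherjee--Mu\~noz-Ech\'aniz \cite{KLMM}. So are all monodromies of Lefschetz fibrations over a disc with fibre $X$, and hence all monodromies of families of smooth surfaces of a fixed degree in $\CP^3$.
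\item In \cite[Section 1.2]{KLMM} it is asked when a product of Dehn twists in $(-2)$-spheres is smoothly isotopic to the identity. For closed $X$ as in the second part of Theorem~\ref{thm:twists}, the answer after two stabilisations is: exactly when it acts trivially on homology.
\item The number two is optimal (see Remark~\ref{rem:sharp}). We do not know whether the number three is.
\item We prove no bound for arbitrary exotic diffeomorphisms. Lin \cite{Lin} found one on a closed manifold that survives one stabilisation, and Kang--Park--Taniguchi \cite{KPT} found one on a contractible manifold that survives two.
\end{enumerate}
\end{nrem}

Both theorems are consequences of the following statement.

\begin{thm}\label{thm:main}
Suppose that $\partial X\neq\varnothing$ and that $\oH_2(X)$ contains a hyperbolic plane. Then there is a subgroup $\Sigma\subset\pi_0(\Diff_\partial(X\sharp W_2))$ which maps isomorphically onto $\pi_0(\Homeo_\partial(X\sharp W_2))$ and contains the stabilisations of all sphere twists of $X\sharp W_1$.
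\end{thm}

If $\partial X\neq\varnothing$, then Theorem~\ref{thm:split} follows by applying this to $X\sharp W_{g-2}$, and Theorem~\ref{thm:twists} by applying it to $X$ or to $X\sharp W_1$. If $X$ is closed, we first remove a disc, which we choose disjoint from the supports of the given sphere twists. This does not change the topological mapping class group.

To prove Theorem~\ref{thm:main}, we use Gabai's light bulb theorem to single out one isotopy class of spheres in each suitable homology class. The use of that theorem together with a stabilisation goes back to Auckly--Kim--Melvin--Ruberman--Schwartz \cite{AKMRS}. Wall's diffeomorphisms associated to our spheres satisfy relations of the kind that van der Kallen \cite{vdK} used to present Steinberg groups. We show that these relations leave only a group of order four to be killed, and that this group dies because reflections in disjoint spheres commute. We begin with the algebra.

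\subsection*{Lattices}
Let $V$ be a finite-dimensional $\bfQ$-vector space with a nondegenerate symmetric bilinear form. A \emph{lattice} is a finitely generated subgroup $L\subset V$ on which the form is integral. The form may be degenerate on $L$. We put $L^\vee\coloneqq\{y\in V\mid y\cdot L\subset\bfZ\}$ and write $\tO(L)$ for the group of isometries of $V$ that preserve $L$ and act trivially on $L^\vee/L$. We have $L^{\vee\vee}=L$, and $\tO(L')\subset\tO(L)$ for $L'\subset L$. If $L$ is unimodular, then $\tO(L)$ is its orthogonal group $\oO(L)$.

Now let $L$ be even. We denote by $I(L)$ the simplicial complex whose simplices are the sets $\{v_0,\dots,v_k\}\subset L$ with $v_i\cdot v_j=0$ for all $i,j$, and for which the map $(v_i\cdot-)_i\colon L\ra\bfZ^{k+1}$ is surjective. For a vertex $e$ of $I(L)$ and $v\in L\cap e^\perp$, the \emph{Eichler transformation} $T(e,v)\in\tO(L)$ is given by
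\[T(e,v)y\coloneqq y+(y\cdot e)v-(y\cdot v)e-\tfrac12v^2(y\cdot e)e.\]
It is additive in $v$, and trivial if and only if $v\in\bfZ e$. These transformations generate a normal subgroup $\oE(L)\subset\tO(L)$. We will often use that
\begin{equation}\label{equ:torsor}
T(e,y'-y)y=y'\qquad\text{if }\ y\cdot e=y'\cdot e=1,\quad y^2=y'^2,\quad y'-y\in L.
\end{equation}
Indeed, the left-hand side has the form $y'+ke$, and comparing squares gives $k=0$.

The symbols $P_1,P_2,P_3$ stand for pairwise orthogonal hyperbolic planes, where $P_i$ has basis $e_i,e_{-i}$. The first two parts of the next lemma are a form of Eichler's criterion (cf.\ \cite[Proposition 3.3]{GHS}).

\begin{lem}\label{lem:eichler}
Let $L$ be an even lattice containing $P_1\oplus P_2$.
\begin{enumerate}
\item Every $y\in L^\vee$ can be moved into $P_1^\perp$ by an element of $\oE(P_1\oplus P_2)$.
\item If $y,y'\in V$ satisfy $y\cdot L=y'\cdot L=\bfZ$, $y^2=y'^2$, and $y'-y\in L$, then a product of transformations $T(e_{\pm1},v)$ with $v\in L$ sends $y$ to $y'$. In particular, this holds for any two vertices of $I(L)$.
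\item We have $\tO(L)=\oE(L)\rtimes\oO(P_2)$.
\end{enumerate}
\end{lem}

\begin{proof}
Identify $ae_2+be_1+ce_{-1}+de_{-2}$ with the matrix $\left[\begin{smallmatrix}a&b\\-c&d\end{smallmatrix}\right]$. The four transformations $T(e_{\pm1},e_{\pm2})$ act as the elementary row and column operations. They can therefore make the component of $y$ in $P_1\oplus P_2$ diagonal, which shows (i).

In (ii) we may thus assume that $y\in P_1^\perp$. Choose $v\in L\cap P_1^\perp$ with $y\cdot v=-1$. Then $T(e_{-1},v)y=y+e_{-1}$ pairs to $1$ with $e_1$. Do the same for $y'$ and apply \eqref{equ:torsor}.

For (iii), note that $\oE(L)$ lies in the identity component of the real orthogonal group of $V$, and that this component meets $\oO(P_2)\cong(\bfZ/2)^2$ trivially. We show by induction on the rank of $L$ that every $g\in\tO(L)$ lies in $\oE(L)\oO(P_2)$. If $L=P_1\oplus P_2$, then by (ii) and \eqref{equ:torsor} we may assume that $g$ fixes $e_1$ and $e_{-1}$, so $g\in\oO(P_2)$. Otherwise, choose $\xi\in(P_1\oplus P_2)^\perp$ with $\xi\cdot L=\bfZ$ and put $L'\coloneqq L\cap\xi^\perp$. By (ii) we may assume that $g\xi=\xi$. Then $gy-y\in\xi^\perp$ for all $y\in V$. Since $L'^\vee=L^\vee+\bfQ\xi$, it follows that $g\in\tO(L')$, and the induction hypothesis applies.
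\end{proof}

\begin{lem}\label{lem:odd}
Let $\Lambda$ be a lattice containing a vector $r$ with $r^2=-1$, and let $L\subset\Lambda$ be the sublattice of vectors of even square. Then $\tO(\Lambda)=\tO(L)\rtimes\langle s_r\rangle$, where $s_r$ is the reflection in $r$.
\end{lem}

\begin{proof}
Choose $\omega\in V$ with $\omega\cdot v\equiv v^2/2$ modulo $\bfZ$ for all $v\in\Lambda$, so that $L^\vee=\Lambda^\vee+\bfZ\omega$. Let $g\in\tO(\Lambda)$ and $y\in\Lambda^\vee$. The vector $d=gy-y\in\Lambda$ has $d^2=-2d\cdot y$, so it lies in $L$. Applying this to $g^{-1}$, we see that $(g\omega-\omega)\cdot y=\omega\cdot(g^{-1}y-y)$ is an integer, so $g\omega-\omega\in\Lambda^{\vee\vee}=\Lambda$. Hence $g\mapsto g\omega-\omega$ is a homomorphism $\tO(\Lambda)\ra\Lambda/L\cong\bfZ/2$ with kernel $\tO(L)$. It sends $s_r$ to $2(\omega\cdot r)r$, which is an odd multiple of $r$.
\end{proof}

\begin{lem}\label{lem:connectivity}
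Let $n\in\{2,3\}$. If an even lattice $L$ contains an orthogonal sum $P$ of $n$ hyperbolic planes, then $I(L)$ is $(n-2)$-connected.
\end{lem}

\begin{proof}
We first treat $I(P)$. Taking spans maps its poset of simplices to the poset of nonzero isotropic subspaces of $P\otimes\bfQ$. The latter is $(n-1)$-spherical by the Solomon--Tits theorem (see \cite{Vogtmann}), and the subspaces strictly containing a given $k$-dimensional one $A$ form the analogous poset for $n-k$. The simplices contained in $A$ form the complex of partial bases of $A\cap P\cong\bfZ^k$, which is $(k-1)$-spherical by a theorem of Maazen \cite{Maazen} (see also \cite{DayPutman}). These are the hypotheses of Quillen's fibre theorem \cite[Theorem 9.1]{Quillen}, which shows that $I(P)$ is $(n-1)$-spherical, so $(n-2)$-connected.

For general $L$ we use two observations. Firstly, by repeated use of Lemma~\ref{lem:eichler}(i), any $k<n$ vectors of $L$ are orthogonal to a sum of $n-k$ hyperbolic planes in $P$. Secondly, if a sublattice $K\subset L$ is orthogonal to a simplex $\sigma$ of $I(L)$, then $I(K)$ lies in the link of $\sigma$. Thus every vertex of $I(L)$ is adjacent to one of $I(P)$, which settles the case $n=2$.

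Let $n=3$, and let $v_1,\dots,v_m$ be an edge loop in $I(L)$, indexed cyclically. Choose a vertex $u_i$ of $I(P\cap v_i^\perp\cap v_{i+1}^\perp)$, so that $\{v_i,v_{i+1},u_i\}$ is a simplex. Both $u_{i-1}$ and $u_i$ are vertices of $I(P\cap v_i^\perp)$, which is connected by the case $n=2$. A path between them in this complex lies in the link of $v_i$ and in $I(P)$. So the loop is homotopic to one in $I(P)$, and hence null-homotopic.
\end{proof}

\subsection*{Lifts of Eichler transformations}
Let $L$ be an even lattice and $G$ a group with a homomorphism to $\tO(L)$, through which it acts on $V$. Suppose that $G$ is generated by lifts $x(e,v)$ of the transformations $T(e,v)$, one for each vertex $e$ of $I(L)$ and each $v\in L\cap e^\perp$, such that
\begin{enumerate}[label=(R\arabic*),leftmargin=1.2cm]
\item $x(e,v)x(e,v')=x(e,v+v')$ and $x(e,e)=1$,
\item $gx(e,v)g^{-1}=x(ge,gv)$ for all $g\in G$,
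\item $x(e,e')=x(e',-e)$ for all edges $\{e,e'\}$ of $I(L)$.
\end{enumerate}
We write $U_e\coloneqq\{x(e,v)\mid v\in L\cap e^\perp\}$. By (R1), this is a subgroup that injects into $\tO(L)$. For a sublattice $L'\subset L$, we let $G(L')\subset G$ be the subgroup generated by the $x(e,v)$ with $e$ a vertex of $I(L')$ and $v\in L'\cap e^\perp$. It satisfies the same assumptions with respect to $L'$.

\begin{prop}\label{prop:kernel}
If $L$ contains $P\coloneqq P_1\oplus P_2\oplus P_3$, then the kernel of $G\ra\tO(L)$ lies in $G(P)$.
\end{prop}

\begin{proof}
If $L\neq P$, choose $\xi\in P^\perp$ with $\xi\cdot L=\bfZ$ and put $L'\coloneqq L\cap\xi^\perp$. By induction on the rank, it suffices to show that the kernel lies in $G(L')$. Consider the $G$-set $\Omega\coloneqq G/G(L')$ with the equivariant map $\pi\colon\Omega\ra L^\vee$ that sends the trivial coset $p_0$ to $\xi$. By (R2), the stabiliser of $p\in\Omega$ is $G(L\cap\pi(p)^\perp)$. For a simplex $\sigma$ of $I(L)$, put
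\[\Omega_\sigma\coloneqq\{p\in\Omega\mid\pi(p)\cdot e=1\text{ for all }e\in\sigma\}.\]

We claim that if $\{e,e'\}$ is an edge and $p,q\in\Omega_{\{e,e'\}}$ lie in the same $U_e$-orbit, then they lie in the same $U_{e'}$-orbit. Write $q=x(e,v)p$ and $u\coloneqq e-e'$. Then $\{u,e'\}$ is an edge, and $u$ is orthogonal to $\pi(p)$ and $\pi(q)$. By subtracting a multiple of $e'$, we can make any vector of $L$ orthogonal to $\pi(p)$, or to $\pi(q)$, without changing its products with $e$ and $e'$. Hence $u$ is a vertex of both $I(L\cap\pi(p)^\perp)$ and $I(L\cap\pi(q)^\perp)$, and there is $a\in L\cap\pi(p)^\perp$ with $a\cdot e=a\cdot e'=1$. The element $g\coloneqq x(u,a)$ fixes $p$ and sends $e$ to $e-u=e'$. So (R2) gives
\[gq=x(e',gv)gp=x(e',gv)p\in U_{e'}p.\]
On the other hand, for $k\coloneqq a\cdot\pi(q)$ we have $g=x(u,e')^kx(u,a-ke')$. The second factor fixes $q$, and the first lies in $U_{e'}$ by (R3). Thus $gq\in U_{e'}q$, and the claim follows.

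By the claim, lying in the same $U_e$-orbit is an equivalence relation on $\Omega_\sigma$ that does not depend on the choice of $e\in\sigma$. Let $F_\sigma$ be the set of equivalence classes. For $e\in\sigma$, the map $F_\sigma\ra F_e=\Omega_e/U_e$ is injective by definition. It is also surjective: given $p\in\Omega_e$, choose $v\in L\cap e^\perp$ with $v\cdot e'=1-\pi(p)\cdot e'$ for all other $e'\in\sigma$; then $x(e,v)p\in\Omega_\sigma$.

The sets $F_\sigma$ therefore form a local system on $I(L)$, which is $G$-equivariant by (R2). As $I(L)$ is simply connected by Lemma~\ref{lem:connectivity}, the $G$-set $F$ of global sections maps bijectively to each $F_e$. The group $U_e$ fixes $e$ and acts trivially on $F_e$, so it acts trivially on $F$. These groups generate $G$, so all of $G$ acts trivially on $F$.

Finally, choose $z\in L\cap P^\perp$ with $z\cdot\xi=1$ and put $e\coloneqq z+e_1-\tfrac12z^2e_{-1}$. This is a vertex with $p_0\in\Omega_e$. An element $h$ of the kernel of $G\ra\tO(L)$ fixes $e$ and acts trivially on $F$, so it acts trivially on $F_e$. Thus $hp_0=x(e,v)p_0$ for some $v$. Applying $\pi$ gives $T(e,v)\xi=\xi$, which forces $v\in\bfZ e$. Hence $hp_0=p_0$, that is, $h\in G(L')$.
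\end{proof}

\subsection*{Diffeomorphisms from spheres}
Let $Z$ be a compact oriented simply-connected smooth $4$-manifold with nonempty connected boundary, and let $DZ$ be its double. We put
\[\Gamma\coloneqq\pi_0(\Diff_\partial(Z)),\qquad V\coloneqq\oH_2(DZ;\bfQ),\qquad\Lambda\coloneqq\oH_2(Z)\subset V,\]
and let $L\subset\Lambda$ be the sublattice of classes of even square.

A homeomorphism $\varphi$ of $Z$ extends by the identity to $DZ$. The map $\oH_2(DZ)\ra\oH_2(Z,\partial Z)\cong\mathrm{Hom}(\Lambda,\bfZ)$ is surjective, and $\varphi_*-\mathrm{id}$ is its composition with the \emph{variation} $\oH_2(Z,\partial Z)\ra\oH_2(Z)$ of $\varphi$, which sends a relative cycle $c$ to $\varphi(c)-c$. So $\varphi_*$ lies in $\tO(\Lambda)$ and determines the variation. Since $\partial Z$ is connected, the variation determines $\varphi$ up to topological isotopy by Orson--Powell \cite[Theorem A]{OP}. We therefore have an injection
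\begin{equation}\label{equ:top}
\pi_0(\Homeo_\partial(Z))\lhook\joinrel\lra\tO(\Lambda).
\end{equation}

\subsubsection*{Reflections}
A \emph{sphere} in $Z$ is an oriented smoothly embedded $2$-sphere in the interior. Its parametrised tubular neighbourhood is unique up to isotopy, because $\Diff^+(S^2)$ and $\mathrm{Map}(S^2,\SO(2))$ are connected. A sphere $R$ of square $\pm1$ or $\pm2$ has a \emph{reflection} $\rho_R\in\Gamma$, which is supported in this neighbourhood.

For square $-2$ it is the Dehn twist of $T^*S^2$, and for square $2$ its mirror image. It has order two \cite{Seidel}. For square $\pm1$ it is complex conjugation of $\CP^2$ or $\CPb^2$, isotoped to fix a disc. Here we use the following result of Giansiracusa \cite[Theorem 2.4]{Giansiracusa}.
\begin{equation}\label{equ:puncture}
\parbox{0.85\linewidth}{If a closed simply-connected $4$-manifold has a connected summand $\CP^2$ or $\CPb^2$, then removing discs does not change its mapping class group.}
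\end{equation}
It shows that $\rho_R$ is well defined and has order two in this case as well. In all cases $\rho_R$ acts on $V$ as the reflection in $[R]$, depends only on the isotopy class of $R$, and satisfies $\varphi\rho_R\varphi^{-1}=\rho_{\varphi R}$ for $\varphi\in\Gamma$.

\subsubsection*{Moving arcs}
The next lemma is a version of Wall's construction \cite{Wall}; compare \cite{BG,Kosanovic}.

\begin{lem}\label{lem:arcs}
Let $Y$ be a compact oriented simply-connected $4$-manifold, $D^3\times I\subset Y$ a thickened arc that meets $\partial Y$ in $D^3\times\partial I$, and $C$ the closure of its complement. There is a surjective homomorphism
\[\{v\in\oH_2(Y)\mid v^2\text{ is even}\}\lra\ker\big(\pi_0(\Diff_\partial(C))\ra\pi_0(\Diff_\partial(Y))\big),\]
which is natural with respect to enlarging $Y$ away from the arc. The image of $v$ acts on $\oH_2(C)$ by $z\mapsto z-(z\cdot v)m$, where $m$ is the class of $\partial D^3\times\{\frac12\}$.
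\end{lem}

\begin{proof}
By isotopy extension, the kernel is the image of the fundamental group of the space of thickened arcs with fixed ends. Up to homotopy, this space fibres over the space of embedded arcs with fibre $\Omega\SO(3)$. By Dax's theorem \cite{Dax}, in the form \cite[Theorem 0.3]{GabaiDiscs}, sending a loop of arcs to the sphere that it sweeps out is a surjection onto $\pi_2(Y)$ whose kernel is a quotient of $\bfZ[\pi_1(Y)\setminus\{1\}]$. So in our case the space of arcs has fundamental group $\pi_2(Y)=\oH_2(Y)$. We have $\pi_2(\SO(3))=0$, and the connecting map $\pi_2(Y)\ra\pi_1(\SO(3))$ is evaluation of $w_2(Y)$. This gives the surjection.

Let $\psi_t$ be an isotopy of $Y$ that extends a loop of arcs sweeping out $v$, and let $B\subset C$ be a closed surface of class $z$. The track of $\psi_t^{-1}(B)$ meets the original arc where $B$ meets the moving arc, so algebraically $\pm z\cdot v$ times. Removing neighbourhoods of these points from the track shows that $z-[\psi_1^{-1}(B)]=\pm(z\cdot v)m$ in $\oH_2(C)$. The sign is universal, and we fix it by replacing $v$ with $-v$ if necessary.
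\end{proof}

\subsubsection*{Barbell twists}
Let $N\cong(S^2\times D^2)\natural(S^2\times D^2)$ be the complement of two standard thickened arcs in $D^4$. The meridian spheres of the two arcs are its \emph{cuffs}. By Lemma~\ref{lem:arcs} for $Y=D^4$, filling in the second arc after the first is injective on mapping class groups. So the kernel of $\pi_0(\Diff_\partial(N))\ra\pi_0(\Diff_\partial(D^4))$ agrees with the kernel of filling in the first arc only, and likewise with that of filling in the second only. By the lemma again, it is generated by the class obtained by moving either arc around the cuff of the other. A \emph{barbell twist} is the image of such a generator under an embedding $N\hookrightarrow Z$.

\subsubsection*{The groups $U_S$}
We call a sphere \emph{framed} if its square is $0$. A sphere $R$ is \emph{dual} to a framed sphere $S$ if, after an isotopy, it meets $S$ transversely in a single positive point. A \emph{pair} $(S,S^*)$ consists of two framed spheres that meet in this way, and we then call $S$ \emph{dualisable}.

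Let $S$ be dualisable, of class $e$. The complement $C_S$ of an open tubular neighbourhood of $S$ is simply connected, and $\oH_2(C_S)=\Lambda\cap e^\perp$. Choose an interval $I\subset S^1$ and attach $D^3\times I$ to $C_S$ along $S^2\times I\subset S^2\times S^1\subset\partial C_S$. The result $Y_S$ is simply connected, and $\oH_2(Y_S)=(\Lambda\cap e^\perp)/e$. We define
\[U_S\coloneqq\text{the image in $\Gamma$ of }\ker\big(\pi_0(\Diff_\partial(C_S))\ra\pi_0(\Diff_\partial(Y_S))\big).\]
This subgroup depends only on the isotopy class of $S$, and $\varphi U_S\varphi^{-1}=U_{\varphi S}$ for $\varphi\in\Gamma$.

\begin{lem}\label{lem:US}
Let $(S,S^*)$ be a pair and $e\coloneqq[S]$.
\begin{enumerate}
\item The group $U_S$ maps isomorphically onto $\{T(e,v)\mid v\in L\cap e^\perp\}$. We write $x_S(v)\in U_S$ for the element that acts as $T(e,v)$.
\item Let $Z'\subset Z$ be a compact simply-connected submanifold of codimension zero that contains $S\cup S^*$ in its interior. If $v$ comes from $\oH_2(Z')$, then $x_S(v)$ has a representative supported in $Z'\setminus S$.
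\item If a barbell twist has $S$ as one of its cuffs and the other cuff has class $b$, then it equals $x_S(\pm b)$.
\end{enumerate}
\end{lem}

\begin{proof}
Lemma~\ref{lem:arcs} gives a surjection $(L\cap e^\perp)/e\ra U_S$. By naturality and the same lemma applied to $S\subset DZ$, the image of $v$ agrees with $T(e,v)$ on the hyperplane $e^\perp\subset V$. An isometry of $V$ is determined by its restriction to this hyperplane. As $v\mapsto T(e,v)$ is injective on $(L\cap e^\perp)/e$, this shows (i). Part (ii) is naturality for $Z'\subset Z$.

For (iii), the side of the thickened arc with cuff $S$ is a copy of $S^2\times I$ in $\partial N$. An outer collar of it in $Z$ is a tubular neighbourhood of a sphere isotopic to $S$. If we use this neighbourhood to form $Y_S$, then $Y_S$ contains $N$ with this arc filled in, and the claim again follows from naturality.
\end{proof}

From now on we consider spheres up to isotopy. We use Gabai's light bulb theorem \cite[Theorem 1.2]{GabaiLBT} in the following form: two homologous spheres in $Z$ that are dual to the same framed sphere are isotopic.

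\begin{lem}\label{lem:duals}
Let $S$ be dualisable, of class $e$, and let $R$ be a sphere of class $r$ that is dual to $S$. For every $r'\in\Lambda$ with $r'\cdot e=1$ and $r'^2=r^2$, there is exactly one sphere of class $r'$ dual to $S$, namely $x_S(r'-r)R$.
\end{lem}

\begin{proof}
The class $r'-r$ is even and orthogonal to $e$. The diffeomorphism $x_S(r'-r)$ fixes $S$, and it sends $r$ to $r'$ by \eqref{equ:torsor}. Uniqueness is the light bulb theorem.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:main}}
We now take $Z\coloneqq X\sharp W_2$. For $i=1,2$, let $S_i=S^2\times\{*\}$ and $S_{-i}=\{*\}\times S^2$ be the factors of the $i$th summand $S^2\times S^2$, with classes $e_i$ and $e_{-i}$. They span hyperbolic planes $P_1$ and $P_2$. We choose a hyperbolic plane $P_3\subset\oH_2(X)$, which need not be represented by spheres in $X$, and put $P\coloneqq P_1\oplus P_2\oplus P_3\subset L$.

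\subsubsection*{A coherent choice of spheres}
Homologous framed spheres in $Z$ need not be isotopic. The following proposition selects one for each vertex of $I(L)$.

\begin{prop}\label{prop:family}
There is a family of dualisable spheres $S_e$ of class $e$, indexed by the vertices $e$ of $I(L)$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $S_{e_i}=S_i$ for $i=\pm1,\pm2$.
\item If $\{e,e'\}$ is an edge, then $S_e$ and $S_{e'}$ have disjoint representatives.
\item If $\varphi\in\Gamma$ satisfies $\varphi S_e=S_{\varphi e}$ for one vertex $e$, then it does so for all.
\item Every framed sphere that is dual to a member of the family belongs to the family.
\end{enumerate}
\end{prop}

\begin{proof}
Let $F_e$ be the set of spheres of class $e$ in the $\Gamma$-orbit of $S_1$. This orbit contains $S_{-1}$, as one sees by exchanging the factors of $S^2\times S^2$. By Lemma~\ref{lem:duals}, it therefore contains all framed duals of its members. For vertices $e,f$ with $e\cdot f=1$, the same lemma shows that duality is a bijection $F_e\cong F_f$.

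Let $\{e,e'\}$ be an edge and $S\in F_e$. We make two claims.
\begin{enumerate}[label=(\arabic*)]
\item There are disjoint pairs $(S,S^*)$ and $(S',S'^*)$ with $[S']=e'$.
\item For any such pairs, $S$ and $S'$ have a common dual in every class $f$ with $f^2=0$ and $f\cdot e=f\cdot e'=1$.
\end{enumerate}

For (1), choose $b\in L$ with $b\cdot e=1$ and $b\cdot e'=0$, and subtract $\frac12b^2e$ to arrange that $b^2=0$. After applying a diffeomorphism we may assume that $S=S_1$, and after applying some $x_{S_1}(v)$ that $b=e_{-1}$. Then $e'$ is a vertex of $I(L\cap P_1^\perp)$. The lattice $L\cap P_1^\perp$ contains $P_2\oplus P_3$. So by Lemma~\ref{lem:eichler}(ii), a product of elements $x_{S_{\pm2}}(v)$ with $v\in L\cap P_1^\perp$ sends $e_2$ to $e'$. By Lemma~\ref{lem:US}(ii), this product has a representative supported away from $S_1\cup S_{-1}$. It carries $(S_2,S_{-2})$ to the required pair.

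For (2), tubing $S^*$ to $S'^*$ gives a framed common dual of $S$ and $S'$, of some class $f_0$. The class $v\coloneqq f-f_0$ is even and orthogonal to $e$ and $e'$. By Lemma~\ref{lem:US}(ii) for $Z'=C_{S'}$, the element $x_S(v)$ has a representative that fixes $S\cup S'$. It sends $f_0$ to $f$ by \eqref{equ:torsor}, so it carries our common dual to one of class $f$.

For every simplex $\sigma$ of $I(L)$ there is a vertex $f$ with $f\cdot e=1$ for all $e\in\sigma$. For $e,e'\in\sigma$ it gives a bijection $F_e\cong F_f\cong F_{e'}$. By the two claims, this bijection sends $S$ to $S'$, so it does not depend on $f$. Using a single $f$ for all vertices of a $2$-simplex shows that these bijections define a local system on $I(L)$, which is clearly $\Gamma$-equivariant. As $I(L)$ is simply connected by Lemma~\ref{lem:connectivity}, there is a unique section $e\mapsto S_e$ with $S_{e_1}=S_1$.

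Property (b) follows from (1). Property (a) follows from (2), applied first to $S_1$ and $S_{\pm2}$, and then to $S_2$ and $S_{-1}$. For (c), note that $e\mapsto\varphi S_{\varphi^{-1}e}$ is another section, and that two sections agreeing at one vertex are equal. In particular, each $x_{S_e}(v)$ preserves the family, because it fixes $S_e$. By Lemma~\ref{lem:eichler}(ii), these elements generate a group that acts transitively on the family. It thus suffices to check (d) for duals of $S_1$. By Lemma~\ref{lem:duals} these have the form $x_{S_1}(v)S_{-1}$, so they belong to the family.
\end{proof}

Put $x(e,v)\coloneqq x_{S_e}(v)$, and let $G\subset\Gamma$ be the subgroup generated by these elements. Its image in $\tO(\Lambda)$ is $\oE(L)$. If $\varphi\in\Gamma$ preserves the family, then
\begin{equation}\label{equ:conjugation}
\varphi\,x(e,v)\,\varphi^{-1}=x(\varphi e,\varphi v).
\end{equation}
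By (c), this applies to all elements of $G$, and to all diffeomorphisms supported away from $S_1$ or from $S_2$. So (R2) holds, and (R1) holds by Lemma~\ref{lem:US}(i).

For an edge $\{e,e'\}$, property (b) provides a barbell with cuffs $S_e$ and $S_{e'}$. By Lemma~\ref{lem:US}(iii), its twist is $x(e,\pm e')$ and lies in $U_{S_{e'}}$. As $T(e,e')=T(e',-e)$, this gives (R3).

\subsubsection*{The group $G$ injects}
For $i=1,2$, let $R_i^+$ and $R_i^-$ be the graphs of the identity and of the antipodal map in the $i$th summand $S^2\times S^2$. The sphere $R_i^\pm$ has class $e_i\pm e_{-i}$ and is dual to $S_{-i}$. These four spheres are disjoint, so their reflections $\rho_i^\pm$ are commuting involutions. They preserve the family, and $\rho_2^+$ and $\rho_2^-$ map to generators of $\oO(P_2)$.

\begin{prop}\label{prop:injective}
The homomorphism $G\ra\oE(L)$ is an isomorphism.
\end{prop}

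\begin{proof}
By Proposition~\ref{prop:kernel}, it suffices to show that $G(P)\ra\oO(P)$ is injective.

We first show that $G(P)$ is a quotient of the Steinberg group $\St_4(\bfZ)$. Identify $P$ with $\wedge^2\bfZ^4$ so that the standard basis corresponds to the $e_i$ up to sign. The twelve elementary matrices then act as transformations $T(e_i,\pm e_j)$, one for each unordered pair $\{i,j\}$ with $i\neq\pm j$, and transposition corresponds to replacing $\{i,j\}$ by $\{-i,-j\}$. We lift them to the elements $x(e_i,\pm e_j)$. By (R3), this does not depend on the order of $i$ and $j$.

Each Steinberg relation equates the commutator of the generators for two pairs $\{i,j\}$ and $\{k,l\}\neq\{-i,-j\}$ with $1$ or with a third generator. We may assume that $-i\notin\{k,l\}$. Then $T(e_k,\pm e_l)$ fixes $e_i$, so the commutator lies in $U_{e_i}$ by (R2). The relation holds in $\oO(P)$, so the third generator, if there is one, acts as some $T(e_i,v)$. It therefore has $i$ as one of its indices, and lies in $U_{e_i}$ too. As $U_{e_i}$ injects into $\tO(L)$, the relation holds in $G(P)$. We obtain a homomorphism $\St_4(\bfZ)\ra G(P)$. Its image contains all $x(e_{\pm1},v)$ with $v\in P$, so it is surjective by Lemma~\ref{lem:eichler}(ii) and (R2).

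By \cite[Theorem 10.1]{Milnor}, the kernel of $\St_4(\bfZ)\ra\SL_4(\bfZ)$ is central of order two, and is generated by the fourth power of the standard lift of a quarter turn in a coordinate plane. Hence $\St_4(\bfZ)$ is the preimage of $\SL_4(\bfZ)$ in the universal cover of $\SL_4(\bfR)$. As $\SL_4(\bfR)$ is a double cover of the identity component of $\oO(P\otimes\bfR)=\oO(3,3)$, we conclude that
\[K\coloneqq\ker\big(\St_4(\bfZ)\ra\oO(P)\big)=\pi_1(\SO(3)\times\SO(3))\cong(\bfZ/2)^2.\]
Here the two factors act on the spans of the vectors $e_i+e_{-i}$ and $e_i-e_{-i}$ respectively. It remains to show that $K$ maps trivially to $G(P)$.

By Lemma~\ref{lem:eichler}(ii) and \eqref{equ:torsor}, there is $w\in G(P)$ with $we_1=e_2$ and $we_{-1}=e_{-2}$. Then $wS_{-1}=S_{-2}$, so $wR_1^\pm=R_2^\pm$ by Lemma~\ref{lem:duals}. The involution $\rho_1^\pm$ normalises $G(P)$ by \eqref{equ:conjugation}, so
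\[\rho_1^\pm\rho_2^\pm=\rho_1^\pm\,w\,(\rho_1^\pm)^{-1}w^{-1}\in G(P).\]
Choose a preimage $a^\pm\in\St_4(\bfZ)$ of this element. It acts on $P\otimes\bfR$ as the rotation by $\pi$ in the plane spanned by $e_1\pm e_{-1}$ and $e_2\pm e_{-2}$. Since $K$ is central of exponent two, $(a^\pm)^2\in K$ is the class of the full rotation in this plane. Thus $(a^+)^2$ and $(a^-)^2$ generate $K$. Their images in $G(P)$ are $(\rho_1^\pm\rho_2^\pm)^2=1$.
\end{proof}

\subsubsection*{The subgroup $\Sigma$}
If $\Lambda$ is even, we let $\Sigma\subset\Gamma$ be generated by $G$, $\rho_2^+$, and $\rho_2^-$. If $\Lambda$ is odd, we add the reflection in a sphere $R_0\subset X\sharp W_1$ of square $-1$ that is dual to $S_{-1}$.

Such a sphere is obtained by Norman's trick \cite{Norman}. Tube an immersed sphere of odd square in $X$ to $S_1$, and remove its double points by tubing into parallel copies of $S_{-1}$. Then adjust the square in steps of $\pm2$ by adding further parallel copies of $S_{-1}$ with either orientation, resolving the intersection point each time.

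The two or three added reflections are commuting involutions, and they normalise $G$ by \eqref{equ:conjugation}. By Lemmas~\ref{lem:eichler}(iii) and~\ref{lem:odd}, the group that they generate maps isomorphically onto $\tO(\Lambda)/\oE(L)$. With Proposition~\ref{prop:injective}, it follows that $\Sigma\ra\tO(\Lambda)$ is an isomorphism. This map factors through the injection \eqref{equ:top}, so $\Sigma\ra\pi_0(\Homeo_\partial(Z))$ is an isomorphism too. This proves the first assertion of Theorem~\ref{thm:main}.

\subsubsection*{Sphere twists lie in $\Sigma$}
Call a sphere \emph{standard} if it is dual to some $S_e$. Since $G$ acts transitively on the family, Lemma~\ref{lem:duals} shows that any two standard spheres of the same square lie in the same $G$-orbit.

\begin{lem}\label{lem:standard}
The reflection in any standard sphere of square $\pm1$ or $\pm2$ lies in $\Sigma$.
\end{lem}

\begin{proof}
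It suffices to check one standard sphere of each square that occurs. For the squares $2$, $-2$, and $-1$ we can take $R_2^+$, $R_2^-$, and $R_0$.

For the square $1$, let $M$ be the blow-up of $\CP^1\times\CP^1$ at a real point. A neighbourhood of $R_0\cup S_2\cup S_{-2}$ and a connecting arc is a punctured copy of $M$ in $Z$, in which $R_0$ is the exceptional curve and $S_{\pm2}$ are general fibres of the two rulings. The surface $M$ is also the blow-up of $\CP^2$ at two real points. The exceptional curves $E_1,E_2$ of this description are the proper transforms of the two fibres through the blown-up point. A general real line $Q\subset\CP^2$ becomes the proper transform of a curve of bidegree $(1,1)$ through that point. Each of $E_1,E_2,Q$ is thus dual to $S_2$ or $S_{-2}$, so is standard.

We compute the mapping class of complex conjugation on $M$ from both descriptions. The blow-up at a real point is an equivariant connected sum with $\CPb^2$, so the second description gives $\rho_Q\rho_{E_1}\rho_{E_2}$. The first gives the product of $\rho_{R_0}$ with complex conjugation on $\CP^1\times\CP^1$. By \eqref{equ:puncture}, the choices made on the necks do not matter.

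On $S^2\times S^2$, the reflection in the antidiagonal is isotopic to $(x,y)\mapsto(y,x)$. Indeed, the normalised geodesic flow that defines it rotates $(x,y)$ about the axis $x+y$, and this flow extends over the diagonal, so the cut-off can be removed (cf.\ \cite{Seidel}). Conjugating by $(x,y)\mapsto(x,-y)$ shows that the reflection in the diagonal is isotopic to $(x,y)\mapsto(-y,-x)$. The product of the two is $(x,y)\mapsto(-x,-y)$, which is isotopic to complex conjugation. Hence
\[\rho_Q\,\rho_{E_1}\,\rho_{E_2}=\rho_2^+\,\rho_2^-\,\rho_{R_0}\]
in $\pi_0(\Diff^+(M))$. By \eqref{equ:puncture}, this also holds in the punctured manifold, and so in $\Gamma$. All factors other than $\rho_Q$ lie in $\Sigma$, so $\rho_Q$ does too.
\end{proof}

Now let $\tau$ be the stabilisation of a sphere twist of $X\sharp W_1$. It is supported in a thin neighbourhood of a \emph{spine} that is disjoint from $S_2\cup S_{-2}$. The spine is either a sphere $R$, or the union of two cuffs and an arc, in which case we let $R$ be one of the cuffs.

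Tube $R$ to a parallel copy of $S_2$ in $C_{S_2}$, along an arc that avoids $S_{\pm2}$ and the rest of the spine. The resulting sphere $R'\subset C_{S_2}$ has the same square as $R$ and is dual to $S_{-2}$. In $Y_{S_2}$, the parallel copy of $S_2$ bounds a $3$-ball, whose interior we may take disjoint from the spine and the tube. Pushing a small disc of $R$ along the arc and across this ball is an isotopy of $Y_{S_2}$, which carries the spine to one in which $R$ is replaced by $R'$.

The sphere twist $\tau'$ along the new spine is thus supported in $C_{S_2}$, and isotopic to $\tau$ as a diffeomorphism of $Y_{S_2}$. By the definition of $U_{S_2}$, this means that $\tau'\tau^{-1}\in U_{S_2}\subset G$. If $\tau'$ is a reflection, then it lies in $\Sigma$ by Lemma~\ref{lem:standard}. If it is a barbell twist, then $R'$ belongs to the family by Proposition~\ref{prop:family}(d), so $\tau'\in U_{R'}\subset G$ by Lemma~\ref{lem:US}(iii). In both cases $\tau\in\Sigma$, which finishes the proof of Theorem~\ref{thm:main}.\qed

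\begin{rem}
The family $(S_e)$ depends only on the isotopy class of $S_1$, and hence so does $\Sigma$. Moreover, $\Sigma$ is generated by $U_{S_1}$, $U_{S_{-1}}$, and reflections in spheres dual to $S_{-1}$ or $S_{-2}$. The splittings in Theorem~\ref{thm:split} are therefore compatible with further stabilisations.
\end{rem}

\begin{rem}
Theorem~\ref{thm:main} also shows that one stabilisation suffices in Theorem~\ref{thm:twists} if $X\cong X'\sharp W_1$ and $\oH_2(X')$ contains a hyperbolic plane.
\end{rem}

\begin{rem}\label{rem:sharp}
In general, one stabilisation does not suffice. Let $X$ be the complement of a disc in a $K3$ surface, and choose $P_1\oplus P_2\oplus P_3\subset\oH_2(X)$. Let $a$ and $b$ be the isometries that act as $-1$ on $P_1\oplus P_2$ and on $P_2\oplus P_3$ respectively, and as the identity on the orthogonal complements. They preserve the orientation of maximal positive subspaces, so they are induced by products $\tilde a$ and $\tilde b$ of reflections in embedded $(-2)$-spheres (see \cite[Chapters 7 and 14]{Huybrechts}). The commutator $[\tilde a,\tilde b]$ is topologically trivial.

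Suppose that it became smoothly trivial in $X\sharp W_1$. Then there would be a smooth $K3\sharp W_1$-bundle over the torus with monodromies $a$ and $b$ that contains a trivial disc bundle, and hence has a fibrewise spin structure. Its bundle $H^+$ of maximal positive subspaces would have rank $4$ and total Stiefel--Whitney class $(1+s)(1+s+t)(1+t)=1+st$, where $s,t$ is the standard basis of $\oH^1(T^2;\bfZ/2)$. But by \cite[Theorem 1.2]{BaragliaConstraints}, the fibre of a spin family with $w_{b_+-2}(H^+)\neq0$ has nonnegative signature, whereas $K3\sharp W_1$ has signature $-16$.
\end{rem}

\end{document}
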